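\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{remarks}[thm]{Remarks}
\newcommand{\bC}{\mathbb C}\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\SL}{\operatorname{SL}}

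\begin{document}

\title[Orthogonal lattices near the mean spacing]{Integer points on spheres and their orthogonal lattices near the mean spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linnik and Duke showed that the integer points on a large sphere equidistribute. Aka, Einsiedler and Shapira showed, under two congruence conditions, that they do so jointly with the shapes of their orthogonal lattices. We prove that on every large admissible sphere this joint equidistribution persists at all scales down to almost the mean spacing of the points. The proof combines an inverse theorem for the larger sieve, a transversality property of plane curves under the class group, and the spectral gap of Hecke operators.
\end{abstract}

\maketitle

\section{Introduction}

By the three squares theorem of Legendre and Gauss, the set
\[
\bS^2(D)=\{v\in\bZ^3_{\rm prim}:\|v\|^2=D\}
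\]
has an element precisely when $D$ lies in $\bD=\{D\ge1:D\not\equiv0,4,7\bmod 8\}$. It then has $D^{1/2+o(1)}$ elements, and as $D\to\infty$ their directions equidistribute on the unit sphere $\bS^2$. Linnik \cite{Li} proved this under a splitting condition at a fixed prime, and Duke \cite{Du} proved it in general.

Aka, Einsiedler and Shapira \cite{AES} studied the direction of $v$ together with a second invariant. The lattice $\Lambda_v=\bZ^3\cap v^\perp$ has covolume $\sqrt D$ and is oriented by $v$. Its class up to rotation and scaling is its \emph{shape} $[\Lambda_v]$, a point of the modular surface $\cX_2=\SL_2(\bZ)\backslash\bH$. Let $\mu_D$ be the normalized counting measure on
\[
\Bigl\{\Bigl(\frac v{\|v\|},[\Lambda_v]\Bigr):v\in\bS^2(D)\Bigr\}\subset\bS^2\times\cX_2,
\]
and let $m$ be the product of the uniform probability measures. They conjectured that $\mu_D\to m$. They proved it for square-free $D$ such that two fixed odd primes split in $\bQ(\sqrt{-D})$.

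Weak$^*$ convergence concerns windows of fixed size. We ask how small a window can be before equidistribution breaks down. Up to logarithms, the product of a cap of radius $r$ and a hyperbolic disc of radius $s$ should contain
\[
M=\sqrt D\,r^2s^2
\]
points, so nothing can hold when $M$ is much smaller than one. We show that this is nearly the only obstruction. Say that $F:\bS^2\times\cX_2\to[-1,1]$ \emph{has scale $(r,s)$} if
\[
|F(x,z)-F(x',z')|\le\frac{\dist(x,x')}r+\frac{\dist(z,z')}s ,
\]
and let $\tau$ denote the divisor function.

\begin{thm}[Main Theorem]\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $D\in\bD$ with $D\ge C$, let $0<r,s\le1$, and suppose that $M\ge(\tau(D)\log D)^C$. Then every $F$ of scale $(r,s)$ satisfies
\[
\Bigl|\int F\,d\mu_D-\int F\,dm\Bigr|\le C\,(\log\log D)\,M^{-c/\log\log D}.
\]
\end{thm}

\begin{cor}\label{cor:balls}
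Let $C$ be a sufficiently large absolute constant. Let $D\to\infty$ in $\bD$, and let $r\le1$ and $s\to0$ satisfy
\[
\sqrt D\,r^2s^2\ge\tau(D)^C(\log D)^{C\log\log\log D}.
\]
Then, for all centers $(x,z)$ outside a set of measure $o(1)$, the window $B=B(x,r)\times B(z,s)$ satisfies $\mu_D(B)=(1+o(1))\,m(B)$. This applies in particular to $r=s=D^{-1/8+\epsilon}$ for any fixed $0<\epsilon<1/8$.
\end{cor}

\begin{remarks}
The exponent $1/8$ is optimal. More precisely, $|\bS^2(D)|\ll\sqrt D(\log D)^2$, so almost every window is empty once $M=o((\log D)^{-2})$. Some power of $\tau(D)$ is also needed in Theorem \ref{thm:main}: for square-free $D$, genus theory shows that only $O(|\bS^2(D)|/\tau(D))$ different shapes occur.

Earlier results on the joint problem concern fixed test functions. The proof in \cite{AES} rests on the joinings theorem of Einsiedler and Lindenstrauss \cite{EL} and gives no rate. Blomer and Brumley \cite{BB} approached such problems under the generalized Riemann hypothesis. Blomer, Brumley and Radziwi\l\l\ \cite{BBR} proved $\mu_D\to m$ for square-free $D$ under a mild zero-free hypothesis, which now follows from \cite{OA}. Their error term is at best a negative power of $\log\log D$.

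For a single factor, the optimal scale was reached by Ellenberg, Michel and Venkatesh \cite{EMV} for residue classes under Linnik's splitting condition. For balls it was reached under the Lindel\"of hypothesis by Bourgain, Rudnick and Sarnak \cite{BRS} and by Humphries and Radziwi\l\l\ \cite{HR}.

In outline we follow Linnik's method as presented in \cite{EMV}, which plays a large deviation estimate against a non-concentration estimate. For the former we average over the divisors of a product of many split primes and use moments of increasing order. This idea is taken from K.-S.~Kim's proof of the mixing conjecture \cite{Ki}. Non-concentration is usually obtained by counting close pairs of points; see \cite{KWY,Ki} for related joint problems. We do not know how to make that count near the mean spacing, and the main point of this paper is to replace it. An argument of Walsh \cite{Wa}, which develops the larger sieve \cite{Ga,HV}, shows that the points of a small window either are well spread modulo most primes or lie on a plane curve. We exclude the curves by using that the class group moves the shape twice as fast as the direction. The same difference of speeds creates a difficulty: a step at $p$ depends on the shape modulo $p^2$, while the sieve sees it only modulo $p$. We make up the loss by using the spectral gaps of both factors at once. Neither Duke's theorem nor measure rigidity is used.

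Our split primes come from the zero-free half-plane in the recent preprint \cite{OA}, which enters only through Lemma \ref{lem:primes}.

Two questions of \cite{AES} are not settled here. We do not obtain the power saving in the Weyl sums asked for in Zhang's appendix to that paper. We also do not treat the refinement from lattices to grids, which Khayutin \cite{Kh} proved at a fixed scale under two splitting conditions.
\end{remarks}

\section{Notation and organization of the paper}

Throughout, $D\in\bD$ is large and all implied constants are absolute. We put
\[
\cL=\tau(D)\log D,\qquad P_0=(\log D)^{30},
\]
and write $A\lesssim B$ for $A\le\cL^{O(1)}B$. Uniform probability measures are denoted by $m$.

Let $E=\bQ(i,\sqrt{-D})\subset\bC$. A \emph{split place} above a prime $p\nmid2D$ is an embedding $\fp:E\to\bQ_p$. There are at most four of them, and one exists exactly when $-1$ and $-D$ are squares modulo $p$. We write $\bar\fp$ for the composite of $\fp$ with complex conjugation. A split place defines a valuation $\ord_\fp$ and a reduction map $E\to\bP^1(\bF_p)$. A nonzero element of $E$ of logarithmic Weil height at most $H$ is a unit at all but $O(H)$ split places.

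\begin{thm}[{\cite[Theorem 1.1]{OA}}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{thm}

\begin{lem}\label{lem:primes}
For $P\ge P_0$, the number of primes in $(P,2P]$ that lie below a split place is $\gg P/\log P$. Moreover $|\bS^2(D)|\gg\sqrt D/(\log D)^2$.
\end{lem}

\begin{proof}
Theorem \ref{thm:qrh} and the explicit formula give $\sum_{p\le x}\chi(p)\log p\ll x^{7/8}\log^2(Dx)$ for non-principal $\chi$ modulo $4D$. Expanding $(1+(\frac{-1}p))(1+(\frac{-D}p))$ gives the first assertion. By Gauss, $|\bS^2(D)|$ equals $12h(-4D)$ or $24h(-D)$. The character $\chi$ of $\bQ(\sqrt{-D})$ has no exceptional zero, so $L(1,\chi)\gg1/\log D$. The class number formula for orders and the bound $\prod_{p|D}(1-1/p)\gg1/\log D$ give the second assertion.
\end{proof}

In \S\ref{sec:packets} we describe the action of split places on the integer points and cut the ambient space into small boxes. In \S\ref{sec:sieve} we show that the points of a typical box are well spread modulo a suitable prime. In \S\ref{sec:spread} we deduce that a small family of boxes contains few points. In \S\ref{sec:ld} we show that a failure of equidistribution would put many points in a small family of boxes, which proves Theorem \ref{thm:main}.

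\section{Joined packets, Hecke steps and boxes}\label{sec:packets}

We treat three packets in parallel. The index $j=1$ refers to directions, $j=2$ to shapes and $j=3$ to pairs. It is dropped when a statement applies to all three.

\subsection{The packets}
Our lattices are positive definite, integral and oriented, and isomorphisms preserve the form and the orientation. Let $\cA_2$ be the set of classes of lattices $\Lambda$ of rank two and determinant $D$. Let $\cA_1=\cA_3$ be the set of classes of pairs $(L,v)$, where $L$ is unimodular of rank three and $v\in L$ is primitive with $\|v\|^2=D$. Every such $L$ is isomorphic to $\bZ^3$. Hence $\cA_1$ is the quotient of $\bS^2(D)$ by $\Gamma_1=\SO_3(\bZ)$, which acts freely for $D>3$. To $(L,v)$ we attach $\Lambda=L\cap v^\perp\in\cA_2$.

\begin{lem}\label{lem:count}
The fibers of $\cA_3\to\cA_2$ have at most $2\tau(D)$ elements. For $X\le D$, the number of $\Lambda\in\cA_2$ with a nonzero vector of squared length at most $X$ is $\lesssim X$. Finally, $\sqrt D\lesssim|\cA_j|\lesssim\sqrt D$.
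\end{lem}

\begin{proof}
The lattice $L$ is generated over $\Lambda\oplus\bZ v$ by a vector $w+v/D$, where $w$ generates $\Lambda^*/\Lambda\cong\bZ/D\bZ$ and $\|w\|^2+1/D\in\bZ$. Given $\Lambda$, two such classes $w$ differ by a factor $u$ with $u^2\equiv1\bmod D$. This bounds the fibers.

The class of $\Lambda$ is determined by the first row $(x,y)$ of a reduced Gram matrix, with $y$ taken modulo $x$. The congruence $y^2\equiv-D\bmod x$ has at most $2\tau(x)t$ solutions, where $t^2$ is the largest square dividing $\gcd(x,D)$. The sum over $x\le X$ is at most
\[
\sum_{t^2|D}2t\,\tau(t^2)\sum_{x'\le X/t^2}\tau(x')\lesssim X.
\]
Taking $X=2\sqrt D$ covers all classes, and Lemma \ref{lem:primes} completes the proof.
\end{proof}

Let $m_1,m_2$ be an oriented basis of $\Lambda$. There is a unique $\beta\in\bH$ for which $\beta m_1+m_2$ is isotropic. It lies in $E$, has imaginary part $\sqrt D/\|m_1\|^2$, and represents the shape of $\Lambda$ \cite[\S4.1.2]{AES}. The line $\ell^+=E(\beta m_1+m_2)$ depends only on the oriented plane $\Lambda\otimes\bQ$. Let $\ell^-$ be its complex conjugate.

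If $\Lambda$ comes from $(L,v)$ and we choose an oriented orthonormal basis of $L$, then $\ell^+\subset E^3$ is spanned by
\[
\mathbf e(\alpha)=\bigl(\alpha^2-1,\ i(\alpha^2+1),\ 2\alpha\bigr)
\]
for a unique $\alpha\in E$. Indeed, the only isotropic line not of this form is that of $(1,i,0)$, which would force $D=1$. If $(x_1,x_2,x_3)$ spans $\ell^+$, then $\alpha=-x_3/(x_1+ix_2)$.

A \emph{frame} of $a\in\cA_j$ is a basis as above of $L$ (for $j=1$), of $\Lambda$ (for $j=2$), or one of each (for $j=3$). The \emph{coordinates} of a framed point are $\xi(a)=\alpha$, $\beta$ or $(\alpha,\beta)$ respectively. We write $n\in\{1,2\}$ for the number of coordinates.

A split place $\fp$ turns $\ell^\pm$ into the two isotropic lines of $\Lambda\otimes\bQ_p$. As $\Lambda_p=\Lambda\otimes\bZ_p$ is unimodular, it has a basis $e^+,e^-$ with $e^\pm$ on these lines. We define $\fp(L,v)=(L',v)$, where $L'$ agrees with $L$ away from $p$ and
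\begin{equation}\label{eq:move}
L'_p=\bZ_pv\oplus p^{-1}\bZ_pe^+\oplus p\bZ_pe^- .
\end{equation}
The new orthogonal lattice is homothetic to the sublattice $\Lambda\cap(\bZ_pe^++p^2\Lambda_p)$, which has index $p^2$. On $\cA_2$ we use half of this step: $\fp\Lambda$ is the sublattice $\Lambda\cap(\bZ_pe^++p\Lambda_p)$ with the form divided by $p$. In all three cases $a\mapsto\fp a$ is a permutation of $\cA$ with inverse $a\mapsto\bar\fp a$.

\subsection{Level structures and Hecke steps}
For odd square-free $q$, let $\Sigma(q)$ be the set of choices of an isotropic line in $\bF_p^3$ for each $p|q$. Put
\[
\tilde Z_1(q)=\bS^2\times\Sigma(q),\quad
\tilde Z_2(q)=\bH\times\bP^1(\bZ/q^2\bZ),\quad
\tilde Z_3(q)=\tilde Z_1(q)\times\tilde Z_2(q).
\]
We call the finite coordinate the \emph{label}. Let $\Gamma_2=\operatorname{PSL}_2(\bZ)$, $\Gamma_3=\Gamma_1\times\Gamma_2$ and $Z_j(q)=\Gamma_j\backslash\tilde Z_j(q)$. Once a split place is fixed above each $p|q$, a framed $a\in\cA$ defines a point $\tilde z(a)\in\tilde Z(q)$. Its archimedean part is $v/\sqrt D$, $\beta$ or both, and its label is the reduction of $\ell^+$. The image $z(a)\in Z(q)$ does not depend on the frame.

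For $p\nmid2q$ the sets of \emph{steps} at $p$ are
\[
\cS_1(p)=\Sigma(p),\qquad\cS_2(p)=\bP^1(\bF_p),\qquad\cS_3(p)=\Sigma(p)\times\bP^1(\bZ/p^2\bZ).
\]
A line $\sigma\in\Sigma(p)$ determines a unimodular $p$-neighbor $L'$ of $\bZ^3$, namely the one for which $pL'$ reduces to $\sigma$. Choose $g_\sigma\in\SO_3(\bZ[1/p])$ taking $L'$ to $\bZ^3$. For $\sigma\in\bP^1(\bZ/p^\nu\bZ)$ choose $g_\sigma\in\operatorname{GL}_2^+(\bZ[1/p])$ taking the lattice $\sigma+p^\nu\bZ^2$ to $\bZ^2$. Thus every step gives an isometry $g_\sigma$ of $\tilde Z(q)$, and
\[
T_p\psi(z)=\frac1{|\cS(p)|}\sum_{\sigma\in\cS(p)}\psi(g_\sigma z)
\]
is a self-adjoint Hecke operator on $L^2(Z(q))$. For a framed point $a$, let $\sigma_\fp(a)\in\cS(p)$ be the reduction of $\ell^+$ at $\fp$. It determines the reduction of $\xi(a)$ in $\bP^1(\bF_p)^n$, and by construction
\begin{equation}\label{eq:step}
z(\fp a)=\Gamma g_{\sigma_\fp(a)}\tilde z(a).
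\end{equation}

\begin{lem}\label{lem:gap}
Let $p\nmid2q$ and $p>P_0$, and let $\phi,\psi\ge0$ be bounded measurable functions on $Z_j(q)$. For $j=1,2$ we have
\begin{equation}\label{eq:gap12}
\langle\phi,T_p\psi\rangle\le\|\phi\|_1\|\psi\|_1+2p^{-25/64}\|\phi\|_2\|\psi\|_2 .
\end{equation}
For $j=3$, let $\Theta(\psi)$ be the supremum of the means of $\psi$ over the slices $\{x\}\times Z_2(q)$ and $Z_1(q)\times\{y\}$. Then
\begin{equation}\label{eq:gap3}
\langle\phi,T_p\psi\rangle\ll\|\phi\|_1\Theta(\psi)+p^{-41/32}\|\phi\|_2\|\psi\|_2 ,
\end{equation}
and $T_p$ has norm at most $2p^{-1/2}$ on functions of mean zero.
\end{lem}

\begin{proof}
The space $Z_1(q)$ is an adelic quotient of the projective group of Hamilton's quaternions, with Iwahori level at the primes dividing $q$ and maximal level elsewhere. The reduced norms of the level subgroup include $\widehat\bZ^\times$, so the only character that occurs is the trivial one. The remaining constituents correspond to holomorphic cusp forms \cite{JL}. By Deligne's bound \cite{De}, $T_p$ has norm at most $2\sqrt p/(p+1)$ on functions of mean zero.

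We have $Z_2(q)=\Gamma_0(q^2)\backslash\bH$. Here the bound of Kim and Sarnak \cite{KS} for the cusp forms, together with the temperedness of the continuous spectrum, gives the norm bound $2p^{1/2+7/64}/(p+1)$. This proves \eqref{eq:gap12}.

The average over $\bP^1(\bZ/p^2\bZ)$ on $Z_2(q)$ is $T''=((p+1)T_p^2-1)/p$, which therefore has norm $\ll p^{-25/32}$ on functions of mean zero. The operator for $j=3$ is $T'\otimes T''$, where $T'$ is the operator for $j=1$. This gives the last assertion. If $I',I''$ are the projections to the constants, then
\[
T'\otimes T''=(T'-I')\otimes(T''-I'')+I'\otimes T''+T'\otimes I''-I'\otimes I''.
\]
The first term has norm $\ll p^{-1/2-25/32}$, and each of the others takes $\psi$ to a function bounded by $\Theta(\psi)$. This proves \eqref{eq:gap3}.
\end{proof}

\subsection{Boxes}\label{sub:boxes}
From now on $r,s,M$ are as in Theorem \ref{thm:main}, with $C$ large. Put
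\[
Y=M^{1/8},\qquad J=\Bigl\lfloor\frac{\log Y}{\log(2P_0)}\Bigr\rfloor\ge1,\qquad r_0=\frac rY,\qquad s_0=\frac sY .
\]
By Lemma \ref{lem:primes} we may fix split places $\fq_1,\dots,\fq_J$ above distinct primes $p_1,\dots,p_J\in(P_0,2P_0]$. We work at the level $q=p_1\cdots p_J\le Y$. Note that $|\Sigma(q)|\le2q$ and $|\bP^1(\bZ/q^2\bZ)|\le2q^2$.

Divide the metrics of $\bS^2$ and $\bH$ by $r_0$ and $s_0$, take the maximum on the product, and put points with different labels at infinite distance. Cut a fixed polygonal fundamental domain for $\Gamma_1$ in $\bS^2$ into pieces of rescaled diameter at most $1$ and area $\asymp r_0^2$. Do the same, with area $\asymp s_0^2$, for the part $\operatorname{Im}z\le1/s_0$ of the standard fundamental domain in $\bH$. For $j=1,2$ a \emph{box} is a piece together with a label. For $j=3$ it is a product of two such boxes. Every box has measure $\asymp V_j$ in $Z_j(q)$, where
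\[
V_1=r_0^2/q,\qquad V_2=s_0^2/q^2,\qquad V_3=V_1V_2 .
\]

For each $a$ fix a frame for which $\tilde z(a)$ lies over the closed fundamental domain. For $j=3$ we use the frames already chosen for $j=1,2$. We write $a\in b$ if $\tilde z(a)$ lies in the box $b$, and $|b|$ for the number of such $a$. We record four properties.

\begin{itemize}
\item[(B1)] The number of boxes is $\ll1/V\le\sqrt D/Y\lesssim|\cA|/Y$.
\item[(B2)] The proportion of points lying in no box is $\lesssim1/Y$. This is Lemma \ref{lem:count} with $X=s_0\sqrt D$.
\item[(B3)] A subset of $\tilde Z(q)$ of diameter $O(1)$ meets $\gamma b$ for only $O(1)$ pairs of an element $\gamma\in\Gamma$ and a box $b$. This follows by comparing volumes.
\item[(B4)] Each coordinate of $a$ is a combination of $1,i,\sqrt{-D},i\sqrt{-D}$ whose rational coefficients have numerators and denominators of size at most $D^{O(1)}$. A given value of $\alpha$ is taken by at most one point, since $\ell^+$ determines $v$. A given value of $\beta$ is taken by $\lesssim1$ points, by Lemma \ref{lem:count}.
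\end{itemize}

\section{The larger sieve and plane curves}\label{sec:sieve}

In this section we fix $P$ with $P_0\le P\le Y^{1/20}$. Let $\cP(X)$ be the set of split places above the primes $p\nmid q$ in $(X,2X]$. By Lemma \ref{lem:primes}, $|\cP(X)|\gg X/\log X$ for $X\ge P_0$. We call a point $a\in b$ \emph{crowded} at $\fp\in\cP(P)$ if the coordinates of at least $P^{1/4-n}|b|$ points of $b$ have the same reduction at $\fp$ as $\xi(a)$.

\begin{prop}\label{prop:flat}
For each $j$ there is $\fp\in\cP(P)$ such that the proportion of points of $\cA_j$ which are crowded at $\fp$ or at $\bar\fp$ is $\lesssim P^{-1/8}$.
\end{prop}

\subsection{Crowded points satisfy an equation}
The proof of the next lemma is the sampling argument of Walsh \cite{Wa}.

\begin{lem}\label{lem:sieve}
For every box $b$ there is a nonzero polynomial $f_b$ in $n$ variables, of degree at most $P$ and with integer coefficients of size at most $e^P$, with the following property. A point $a\in b$ with $f_b(\xi(a))\ne0$ is crowded at a proportion $\lesssim P^{-1/8}$ of the places in $\cP(P)$.
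\end{lem}

\begin{proof}
We may assume $|b|>0$. Choose $t=\lceil P^{n-1/4}\log D\rceil$ points of $b$ independently and uniformly. They miss a given crowded residue class at a given place with probability at most $1/D$. There are $O(P^3)=o(D)$ pairs of a place and a crowded class, so some choice meets them all.

Let $d=\lceil(8t)^{1/n}\rceil\ll P^{7/8}\log D$. We look for $f_b$ of degree at most $d$ in each variable that vanishes at the chosen points. By (B4) it suffices to solve $4t$ homogeneous linear equations, with integer coefficients of size $D^{O(d)}$, in at least $8t$ unknowns. Siegel's lemma gives a nonzero solution of size $D^{O(d)}$. Since $d\log D=o(P)$, the degree and the coefficients are as required.

Suppose that $a$ is crowded at $\fp$. Either $\xi(a)$ is not integral at $\fp$, which happens at $O(\log D)$ places, or it is integral and congruent to a zero of $f_b$. In the second case $\ord_\fp f_b(\xi(a))>0$. The number $f_b(\xi(a))$ has height $O(d\log D)$, so if it is nonzero this happens at $O(d\log D)\lesssim P^{7/8}$ places.
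\end{proof}

\subsection{Few points lie on the curves}

\begin{lem}\label{lem:curves}
The proportion of $a\in\cA_j$ that lie in a box $b$ and satisfy $f_b(\xi(a))=0$ is $\lesssim P^{-1/2}$.
\end{lem}

\begin{proof}
For $j=1,2$ each $f_b$ has at most $P$ zeros, so by (B1) and (B4) the proportion is $\lesssim P/Y$.

Let $j=3$. For each point $a$ in question, choose a partial derivative $h_a$ of $f_b$, of order one less than the multiplicity of the zero, such that
\[
h_a(\xi(a))=0,\qquad\nabla h_a(\xi(a))\ne0.
\]
In a given box there are $O(P^2)$ possibilities for $h_a$, and its coefficients have size $e^{O(P\log P)}$.

We first discard the points at which one component of $\nabla h_a$ vanishes, say $\partial_1h_a$. Exactly one irreducible factor $h\in\bC[X_1,X_2]$ of $h_a$ vanishes at $\xi(a)$, it is a simple factor, and $\partial_1h(\xi(a))=0$. If $\partial_1h$ is identically zero, then $h$ determines $\beta$. Otherwise B\'ezout's theorem leaves at most $(\deg h)^2$ possibilities for $\xi(a)$. By (B1) and (B4) we discard a proportion $\lesssim P^4/Y$.

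Let $\cE$ be the set of remaining points and $\delta=|\cE|/|\cA|$. For $a\in\cE$, the slope of the curve $h_a=0$ at $\xi(a)$ is
\[
\rho(a)=-\frac{\partial_1h_a(\xi(a))}{\partial_2h_a(\xi(a))}\in E^\times,
\]
which has height $O(P\log D)$. Call a split place \emph{good} for $a$ if $\xi(a)$ is integral and $\rho(a)$ is a unit there. All but $O(P\log D)$ split places are good for $a$.

Choose $a_0\in\cA$ and $\fp,\fp'\in\cP(P^2)$ independently and uniformly, and put $a=\fp a_0$ and $a'=\fp'a_0$. By the Cauchy--Schwarz inequality, both $a$ and $a'$ lie in $\cE$ with probability at least $\delta^2$. Call the triple $(a_0,\fp,\fp')$ \emph{good} if in addition $p\ne p'$ and $\fp'$ is good for both $a$ and $a'$. Each of the pairs $(a,\fp')$ and $(a',\fp')$ is uniformly distributed on $\cA\times\cP(P^2)$. Hence
\begin{equation}\label{eq:triples}
\delta^2\lesssim\operatorname{Prob}(\text{the triple is good})+P^{-1}.
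\end{equation}

Consider a good triple, and write $\xi(a)=(\alpha,\beta)$ and $\xi(a')=(\alpha',\beta')$. Since $a'=\fp'\bar\fp a$, we may represent $a$ and $a'$ by pairs $(L,v)$ and $(L',v)$ in one rational space, related at $\fp'$ by \eqref{eq:move}. The change of frames is an element $g=(g_1,g_2)\in\SO_3(\bQ)\times\SL_2(\bQ)$ with $g\tilde z(a)=\tilde z(a')$. It acts on coordinates by M\"obius transformations, $\alpha'=\gamma_1(\alpha)$ and $\beta'=\gamma_2(\beta)$. Here $\gamma_2$ is given by $g_2$, and $\gamma_1$ corresponds to $g_1$ under the isomorphism $\operatorname{PGL}_2\cong\SO_3$ over $\bQ(i)$, so that
\[
g_1\mathbf e(X)=\mathbf e(\gamma_1(X))/\gamma_1'(X).
\]

\begin{claim}\label{claim:trans}
The curves $h_a(X_1,X_2)=0$ and $h_{a'}(\gamma_1(X_1),\gamma_2(X_2))=0$ meet transversally at $(\alpha,\beta)$.
\end{claim}

Define $u_1,u_2\in E^\times$ by
\[
g_1\mathbf e(\alpha)=u_1\mathbf e(\alpha'),\qquad g_2\binom\beta1=u_2\binom{\beta'}1 .
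\]
Then $\gamma_1'(\alpha)=u_1^{-1}$ and $\gamma_2'(\beta)=u_2^{-2}$. At $\fp'$ all four coordinates are integral. Therefore $\mathbf e(\alpha)$ and $\binom\beta1$ are primitive, and each represents a generator of $\bZ_{p'}e^+$ in the frame of $a$. Likewise $\mathbf e(\alpha')$ and $\binom{\beta'}1$ represent generators of $p'^{-1}\bZ_{p'}e^+$ in the frame of $a'$. It follows that $\ord_{\fp'}u_1=\ord_{\fp'}u_2=1$. The second curve is smooth at $(\alpha,\beta)$, with slope
\[
\rho(a')\,\frac{\gamma_1'(\alpha)}{\gamma_2'(\beta)}=\rho(a')\,\frac{u_2^2}{u_1}.
\]
This has valuation $1$ at $\fp'$, whereas $\rho(a)$ has valuation $0$. The claim follows.

Now fix $\fp$, $\fp'$ and the box $b$ of $a$, and let $b'$ be the box of $a'$. By \eqref{eq:step}, the transformation $g$ lies in $\Gamma g_{\sigma'}g_\sigma$ for some $\sigma\in\cS(p)$ and $\sigma'\in\cS(p')$. Since $gb$ meets $b'$, property (B3) leaves $O(|\cS(p)||\cS(p')|)=O(P^{12})$ possibilities for $(g,b')$. There are then $O(P^4)$ possibilities for $(h_a,h_{a'})$. By Claim \ref{claim:trans}, $\xi(a)$ is an isolated intersection point of two given curves of degree $O(P)$, so there are $O(P^2)$ possibilities for $a$. By (B1), a triple is good with probability $\lesssim P^{18}/Y\le P^{-2}$. Now \eqref{eq:triples} gives $\delta\lesssim P^{-1/2}$.
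\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
By Lemmas \ref{lem:sieve} and \ref{lem:curves}, the proportion of points crowded at $\fp$ is $\lesssim P^{-1/8}$ on average over $\fp\in\cP(P)$. The same holds with $\bar\fp$ in place of $\fp$, and we add the two averages.
\end{proof}

\section{Three instances of non-concentration}\label{sec:spread}

The following proposition is our substitute for Linnik's basic lemma.

\begin{prop}\label{prop:spread}
Let $j\in\{1,2,3\}$ and $1\le R\le Y$. Any family of at most $1/(RV_j)$ boxes contains a proportion $\lesssim R^{-\kappa_j}$ of $\cA_j$, where $\kappa_1=\kappa_2=1/320$ and $\kappa_3=1/1280$.
\end{prop}

Define the \emph{weight} of a box by $W(b)=|b|/(V|\cA|)$. Put $W(a)=W(b)$ for $a\in b$, and $W(a)=0$ if $a$ lies in no box. In a family as above, the boxes of weight less than $R^{1/2}$ contain a proportion at most $R^{-1/2}$ of the points. So it suffices to prove that
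\begin{equation}\label{eq:heavy}
|\{a\in\cA_j:W(a)\ge R\}|\lesssim R^{-2\kappa_j}|\cA_j|\qquad(1\le R\le Y).
\end{equation}

Put $P=R^{1/20}$. If $P<P_0$, then $R\lesssim1$ and there is nothing to prove. Otherwise take $\fp$ from Proposition \ref{prop:flat}. Say that $a$ \emph{ascends} at $\fp$ if
\[
W(\fp a)\ge\max(R,W(a)).
\]
If $W(a)\ge R$, then either $a$ ascends at $\fp$ or $\fp a$ ascends at $\bar\fp$. By symmetry it is enough to count the points that ascend at $\fp$. We discard those that are crowded or lie in no box, which form a proportion $\lesssim P^{-1/8}$.

Sort the others into $O(\log D)$ classes according to the value $U\in\{R,2R,4R,\dots\}$ for which $U\le\max(R,W(a))<2U$, and fix $U$. A point of this class starts in a box of weight less than $2U$ and moves to a box of weight at least $U$. There are at most $1/(UV)$ boxes of the latter kind. Let $\mathcal T$ be any family of them, and define functions on $Z(q)$ by
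\[
\phi=\sum_{W(b)<2U}W(b)\mathbf 1_b,\qquad
\psi=\mathbf 1_{\{z\,:\,\dist(z,b)\le1\text{ for some }b\in\mathcal T\}}.
\]
Then $\|\phi\|_1\ll1$, $\|\phi\|_2^2\ll U$ and $\|\psi\|_1=\|\psi\|_2^2\ll1/U$.

\begin{claim}\label{claim:edges}
The proportion of uncrowded points $a$ that lie in a box of weight less than $2U$ and have $\fp a$ in a box of $\mathcal T$ is
\[
\ll P^{1/4-n}\,|\cS(p)|\,\langle\phi,T_p\psi\rangle .
\]
\end{claim}

\begin{proof}
Given a box $b$ and a step $\sigma$, at most $P^{1/4-n}|b|$ uncrowded points of $b$ have $\sigma_\fp(a)=\sigma$. If one of them moves into a box of $\mathcal T$, then $\psi=1$ on all of $g_\sigma b$ by \eqref{eq:step}. The number of such steps is therefore at most $|\cS(p)|\inf_bT_p\psi$. Now sum over $b$, using $|b|/|\cA|=VW(b)\asymp m(b)W(b)$.
\end{proof}

\subsection{Proof for $j=1,2$}
Let $\mathcal T$ consist of all boxes of weight at least $U$. We have $n=1$ and $|\cS(p)|\ll P$. By \eqref{eq:gap12}, the bound in Claim \ref{claim:edges} is
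\[
\ll P^{1/4}\bigl(R^{-1}+P^{-25/64}\bigr)\ll P^{-1/8}=R^{-1/160}.
\]
Summing over $U$ gives \eqref{eq:heavy}.

\subsection{Proof for $j=3$}
Now $n=2$ but $|\cS(p)|\asymp P^3$, so Claim \ref{claim:edges} loses a factor $P^{5/4}$. The spectral gap of a single factor cannot pay for this. We therefore use the two cases already proved to make $\Theta(\psi)$ small.

Call a box $b_1$ for $j=1$ \emph{rich} if more than $R^{-1/2}/V_2$ of the boxes $b_1\times b_2$ have weight at least $R$, and define rich boxes $b_2$ symmetrically. At most $1/(RV_1V_2)$ product boxes have weight at least $R$. Hence for $j=1,2$ there are at most $R^{-1/2}/V_j$ rich boxes. By the proposition for $j=1,2$ and Lemma \ref{lem:count}, the product boxes with a rich factor contain a proportion $\lesssim R^{-1/640}$ of $\cA_3$. We discard the points $a$ for which $\fp a$ lies in such a box.

Let $\mathcal T$ consist of the boxes of weight at least $U$ with no rich factor. By (B3), a point $x\in Z_1(q)$ is within distance $1$ of only $O(1)$ boxes $b_1$. Each of these is a factor of at most $R^{-1/2}/V_2$ members of $\mathcal T$. So the mean of $\psi$ on $\{x\}\times Z_2(q)$ is $\ll R^{-1/2}$. The other slices are treated in the same way, and $\Theta(\psi)\ll R^{-1/2}$. By \eqref{eq:gap3}, the bound in Claim \ref{claim:edges} is
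\[
\ll P^{5/4}\bigl(R^{-1/2}+P^{-41/32}\bigr)\ll P^{-1/32}=R^{-1/640}.
\]
Summing over $U$ gives \eqref{eq:heavy} and completes the proof of Proposition \ref{prop:spread}.\qed

\section{Large deviations and equidistribution}\label{sec:ld}

In this section $j=3$. Let $F$ have scale $(r,s)$. Both $\mu_D$ and $m$ are $\Gamma_1$-invariant, so after averaging we may regard $F$ as a function on $Z(1)$. Put $F_0=\frac12(F-\int F\,dm)$.

For $0\le l\le J$ let $q_l=p_1\cdots p_l$, and let $z_l(a)\in Z(q_l)$ be the point defined by the places $\fq_1,\dots,\fq_l$. A point of $\tilde Z(q_l)$ is a point of $\tilde Z(q_{l-1})$ together with a step at $p_l$. Forgetting the step and performing it give two measure preserving maps $\pi_0,\pi_1:Z(q_l)\to Z(q_{l-1})$, and
\begin{equation}\label{eq:pi}
\int(\phi\circ\pi_0)(\psi\circ\pi_1)\,dm=\langle\phi,T_{p_l}\psi\rangle
\end{equation}
for real $\phi,\psi$. Define
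\[
F_l=\tfrac12\bigl(F_{l-1}\circ\pi_0+F_{l-1}\circ\pi_1\bigr).
\]
These functions have mean zero and are bounded by $1$. We have $\pi_0z_l(a)=z_{l-1}(a)$, and $\pi_1z_l(a)=z_{l-1}(\fq_la)$ by \eqref{eq:step}. Since $\fq_l$ permutes $\cA$, it follows that
\begin{equation}\label{eq:inv}
\int F\,d\mu_D-\int F\,dm=\frac2{|\cA|}\sum_{a\in\cA}F_J(z_J(a)).
\end{equation}

\begin{lem}\label{lem:moments}
Let $\eta=0.97$, and let $k\ge16$ be a power of two with $2^k\le P_0/4$. Then $\|F_l\|_k\le k\eta^l$ for $0\le l\le J$.
\end{lem}

\begin{proof}
Let $I$ be the projection to the constants. By Lemma \ref{lem:gap}, $T_{p_l}-I$ has norm at most $2P_0^{-1/2}\le2^{-k/2}$ on $L^2$. Hence \eqref{eq:pi} gives $\|F_l\|_2^2\le\frac35\|F_{l-1}\|_2^2$. Thus $\|F_l\|_{16}\le(3/5)^{l/16}\le\eta^l$, which settles the case $k=16$.

For $k\ge32$ we use induction on $k$ and on $l$, the case $l=0$ being trivial. Put $f=F_{l-1}$ and $A=k\eta^{l-1}$, so that $\|f\|_k\le A$ and $\|f\|_{k/2}\le A/2$. The operator $T_{p_l}-I$ has norm at most $2$ on $L^\infty$. By the Riesz--Thorin theorem it has norm at most $2^{1-t}$ on $L^{k/t}$ for $0\le t\le k/2$. For integers $t$ in this range, H\"older's inequality gives
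\[
|\langle f^{k-t},T_{p_l}f^t\rangle|\le\|f\|_k^{k-t}\|f\|_{k/2}^t+2^{1-t}\|f\|_k^k\le3\cdot2^{-t}A^k .
\]
Expanding $F_l^k$ and using \eqref{eq:pi} and self-adjointness, we obtain
\[
\|F_l\|_k^k\le2^{-k}\cdot2\sum_{t\le k/2}\binom kt\,3\cdot2^{-t}A^k\le6\,(3/4)^kA^k\le(\eta A)^k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k$ as large as Lemma \ref{lem:moments} allows. Then $k\asymp\log\log D$ and $kJ\gg\log Y$. By Markov's inequality, the set
\[
\Omega=\{z\in Z(q):|F_J(z)|>k\eta^{J/2}\}
\]
has measure at most $\eta^{kJ/2}\le Y^{-c_1}$, for an absolute constant $0<c_1\le1$.

For a fixed label, $F_J$ is an average of translates of $F_0$ by isometries of the two factors. It therefore varies by at most $1/Y$ on a box. So any box on which $|F_J|$ somewhere exceeds $k\eta^{J/2}+1/Y$ is contained in $\Omega$, and there are $O(Y^{-c_1}/V)$ such boxes. By Proposition \ref{prop:spread} and (B2), the points lying in these boxes or in no box form a proportion $\lesssim Y^{-c_1\kappa_3}$ of $\cA$. Now \eqref{eq:inv} gives
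\[
\Bigl|\int F\,d\mu_D-\int F\,dm\Bigr|\ll k\eta^{J/2}+Y^{-1}+\cL^{O(1)}Y^{-c_1\kappa_3}.
\]
Since $Y^8=M\ge\cL^C$ with $C$ large, the last two terms are bounded by a fixed negative power of $M$. Since $J\gg\log M/\log\log D$, the first term has the required size.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:balls}]
Let $K$ be the self-adjoint operator on $\bS^2\times\cX_2$ that averages over the products $B(x,r)\times B(z,s)$ in $\bS^2\times\bH$. If $|\phi|\le1$, then a fixed positive multiple of $K\phi$ has scale $(r,s)$. Let $\phi$ be the sign of the function $K\mu_D-1$. Theorem \ref{thm:main} gives
\[
\|K\mu_D-1\|_1=\int K\phi\,d\mu_D-\int K\phi\,dm\ll(\log\log D)^{1-cC}=o(1).
\]
The disc $B(z,s)$ embeds in $\cX_2$ for all $z$ outside a set of measure $O(s)$, and for these $z$ we have $K\mu_D(x,z)=\mu_D(B)/m(B)$. The corollary follows from Markov's inequality.
\end{proof}

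\end{document}
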